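\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\E}{{\mathbf E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\ep}{\varepsilon}
\newcommand{\tmix}{t_{\rm mix}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Is the Ising ferromagnet the slowest spin system?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that among all spin systems with pair interactions of prescribed
strengths, the slowest are Ising ferromagnets in an external field. The graph,
the spin spaces and the temperature are arbitrary. The comparison has constant
$1$, holds for every heat-bath block dynamics, and covers both the relaxation
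time and the entropy factorization constant. Thus bounds proved for the
ferromagnet by censoring or by correlation inequalities, if uniform in the field,
pass without loss to spin glasses, Potts models and vector models. It also
follows that these constants, maximized over the field, increase with every
coupling. The proof writes any such system as a mixture of Ising ferromagnets
that all give the same mean to a chosen function. For the relaxation time the
field can be removed by doubling the couplings and passing to an induced
subgraph, and the factor $2$ is optimal.
\end{abstract}

\section{Introduction}

Much more is known about Glauber dynamics for monotone spin systems than for
others. One reason is the censoring inequality of Peres and Winkler \cite{PW},
which says that, from the top configuration, omitting updates can only slow
convergence. Holroyd \cite{Ho} showed that it fails without monotonicity, and
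Mossel and Sly \cite{MS} identify it as the step that confines their sharp
mixing threshold to monotone systems. Here we take a different route to
non-monotone systems. We prove that each of them is at least as fast as a
monotone one on the same graph.

A second motivation is the principle that ``bigger is slower'' \cite[\S3.1]{PW}.
Peres conjectured that the relaxation time of the ferromagnetic Ising model in
zero field increases with each coupling. Nacu \cite{Na} proved this on the cycle,
and Kargin \cite{Ka} proved monotonicity in the temperature on the complete
graph. A direct comparison of trajectories cannot work, since the expected spin
at a fixed time, starting from all pluses, need not increase with the couplings
\cite{Sh}.

Informally, we prove the following.
\begin{itemize}
\item Measure each pair interaction by its largest cross-ratio. Then any system
is at least as fast as the Ising ferromagnet with the same cross-ratios in its
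worst external field. This holds for single-site and block updates, for variance
and for entropy, and no constant is lost.
\item Once the field is chosen to be the worst one, bigger is slower on every
graph.
\item If the Ising ferromagnet on a graph has bounded susceptibility, then every
system on that graph with no stronger interactions mixes in $O(n\log n)$
single-site updates, whatever the number of spins.
\item Any system relaxes at least as fast as a zero-field ferromagnet with
doubled couplings on some induced subgraph. No factor smaller than $2$ will do.
\end{itemize}
We do \emph{not} prove Peres's conjecture in its original zero-field form. It
would follow from our results if zero were always the worst field, but we show in
\S\ref{sec:path} that this fails already on a path with three vertices.
Precise statements are in \S\ref{sec:main}, and the main proof is in
\S\ref{sec:proof}.

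\subsection{Terminology}

Let $V$ be a set of $n$ sites. A {\bf system} consists of a finite set $S_v$ of
spins for each site, weights $\psi_v:S_v\to[0,\infty)$ that are not identically
zero, and an interaction $\Psi_{uv}:S_u\times S_v\to(0,\infty)$ for each
unordered pair of distinct sites. It defines the distribution
$$
\pi(\sigma)=\frac1Z\prod_v\psi_v(\sigma_v)\prod_{\{u,v\}}\Psi_{uv}(\sigma_u,\sigma_v)
$$
on $\Omega=\prod_vS_v$. For a system on a graph, $\Psi_{uv}\equiv1$ when $u$ and
$v$ are not adjacent. Fields, boundary conditions and pinned spins are all
absorbed in the weights $\psi_v$, on which we impose no bounds.

Throughout, $J=(J_{uv})$ is a symmetric nonnegative matrix with zero diagonal.
The system has {\bf strength at most $J$} if
\begin{equation}\label{strength}
\Psi_{uv}(s,t)\,\Psi_{uv}(s',t')\le e^{4J_{uv}}\,\Psi_{uv}(s,t')\,\Psi_{uv}(s',t)
\end{equation}
for all pairs $\{u,v\}$, all $s,s'\in S_u$ and all $t,t'\in S_v$. For example,
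$\Psi(s,t)=e^{Kst}$ on $\{\pm1\}$ has strength $|K|$, and so does
$e^{K\langle s,t\rangle}$ on unit vectors. The Potts interaction
$e^{K{\bf 1}\{s=t\}}$ has strength $|K|/2$ for every number $q\ge2$ of spins.

The {\bf Ising ferromagnet} with couplings $J$ and field $h\in\R^V$ is
$$
\mu_{J,h}(x)\ \propto\ \exp\Big(\sum_{\{u,v\}}J_{uv}x_ux_v+\sum_vh_vx_v\Big),
\qquad x\in\{\pm1\}^V .
$$
It has strength at most $J$. For $U\subseteq V$ and $g\in\R^U$, we write
$\mu^U_{J,g}$ for the same model with all sites outside $U$ deleted.

Fix rates $\alpha_B\ge0$ for the subsets $B\subseteq V$. In the corresponding
{\bf block dynamics}, the spins in $B$ are resampled at rate $\alpha_B$ from
$\pi$ conditioned on the other spins. Single-site dynamics has $\alpha_B=1$ for
singletons and $\alpha_B=0$ otherwise, so one unit of time corresponds to about
$n$ updates. Let $\pi_Bf$ be the conditional expectation of $f$ given the spins
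outside $B$.

Fix also a continuous convex function $\Phi$ on a closed interval $I$. For
$f:\Omega\to I$ put
\begin{align*}
H_\pi(f)&=\pi\big(\Phi(f)\big)-\Phi\big(\pi(f)\big),\\
D_\pi(f)&=\sum_B\alpha_B\Big[\pi\big(\Phi(f)\big)-\pi\big(\Phi(\pi_Bf)\big)\Big].
\end{align*}
Let $C(\pi)$ be the least $C$ such that $H_\pi(f)\le C\,D_\pi(f)$ for all $f$,
with $C(\pi)=\infty$ if there is none. Two cases matter most.
\begin{itemize}
\item For $\Phi(x)=x^2$, $H$ is the variance and $D$ is the Dirichlet form. Then
$C(\pi)$ is the {\bf relaxation time}, or inverse spectral gap, and we denote it
by $T(\pi)$.
\item For $\Phi(x)=x\log x$ on $[0,\infty)$, $C(\pi)$ is the {\bf entropy
factorization constant}, and we denote it by $A(\pi)$.
\end{itemize}
Finally, let
$$
C^*(J)=\sup_{h\in\R^V}C(\mu_{J,h}),
$$
and define $T^*(J)$ and $A^*(J)$ in the same way.

\subsection{Main results}\label{sec:main}

\begin{theorem}\label{compare}
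For any block rates $\alpha$ and any $\Phi$ as above, every system of strength at
most $J$ satisfies
$$
C(\pi)\le C^*(J).
$$
In particular, $T(\pi)\le T^*(J)$ and $A(\pi)\le A^*(J)$.
\end{theorem}

The bound cannot be improved, because the ferromagnets $\mu_{J,h}$ are among the
systems to which it applies. It extends to continuous spins
(Proposition~\ref{general}). If $J\le J'$ entrywise, then $\mu_{J,h}$ has
strength at most $J'$, so we obtain at once:

\begin{corollary}\label{monotone}
For every block dynamics, $T^*(J)$ and $A^*(J)$ are nondecreasing in each
coupling $J_{uv}$. In particular they cannot decrease when an edge is added or
the temperature is lowered.
\end{corollary}

The relaxation time is at most $1/\log2$ times the mixing time
$\tmix=\tmix(1/4)$; see \cite{LPW}. So any mixing bound for the ferromagnet that
is uniform in the field, such as one obtained by censoring, bounds the relaxation
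time of every system of no greater strength. The next theorem shows how the
entropy version gives mixing times of the right order. Put
$$
d(J)=\max_u\sum_vJ_{uv},\qquad \chi(J)=\max_u\sum_v\mu_{J,0}(x_ux_v).
$$

\begin{theorem}\label{mixing}
For single-site dynamics on any system of strength at most $J$,
$$
\tmix\le\log(8n)+A^*(J)\log\big(1+384\,n\,d(J)\big),
$$
and
\begin{equation}\label{chi}
A^*(J)\le\exp\Big(2d(J)\int_0^1\chi(sJ)\,ds\Big)\le e^{2d(J)\chi(J)} .
\end{equation}
\end{theorem}

\begin{proof}
Write $d=d(J)$. Inequality \eqref{chi} concerns only the ferromagnet, and it
combines two known results. The influence matrix of a measure on $\{\pm1\}^V$ has
entries
$$
\mu(x_v=1\mid x_u=1)-\mu(x_v=1\mid x_u=-1).
$$
Ding, Song and Sun \cite[Theorem 1.1]{DSS} proved that for $\mu_{J,h}$ these
nonnegative entries are at most $\mu_{J,0}(x_ux_v)$, for every $h$. So the top
eigenvalue of this matrix is at most $\chi(J)$.

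The second result is the localization bound of \cite[Theorem 3.21]{CCYZ}, which
builds on \cite{CE}. Let $M$ be positive semidefinite. Suppose that, for each
$s\in[0,1]$ and every $h$, the measure proportional to
$\exp(\frac s2x^{\sf T}Mx+h\cdot x)$ has an influence matrix with top eigenvalue
at most $c(s)$. Then at $s=1$ its single-site entropy factorization constant is
at most $\exp(\|M\|\int_0^1c(s)\,ds)$. Take $M=J+d\cdot{\rm Id}$, which is
positive semidefinite with norm at most $2d$, and $c(s)=\chi(sJ)$. This gives the
first inequality in \eqref{chi}. The second holds because $\chi(sJ)$ increases
with $s$, by Griffiths' inequality.

Now let $\pi$ have strength at most $J$. Choose a reference spin $o_v\in S_v$ at
each site, and replace $\Psi_{uv}(s,t)$ by
\begin{equation}\label{normal}
\frac{\Psi_{uv}(s,t)\,\Psi_{uv}(o_u,o_v)}{\Psi_{uv}(s,o_v)\,\Psi_{uv}(o_u,t)}
\ \in\ [e^{-4J_{uv}},e^{4J_{uv}}],
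\end{equation}
moving the compensating factors into $\psi_u$ and $\psi_v$. Then normalize each
$\psi_v$ to be a probability vector. This changes neither $\pi$ nor the
cross-ratios. An update at $v$ now yields the spin $s$ with probability at most
$e^{8d}\psi_v(s)$, whatever the other spins are. Also
$\pi(\sigma)\ge e^{-4nd}\prod_v\psi_v(\sigma_v)$.

With probability at least $7/8$, every site has been updated by time
$t_0=\log(8n)$. Condition on update times for which this happens, and consider
the last updates of the sites in chronological order. The configuration at time
$t_0$ equals $\sigma$ with probability at most $\prod_ve^{8d}\psi_v(\sigma_v)$.
Its conditional law therefore has density at most $e^{12nd}$ with respect to
$\pi$, and relative entropy at most $12nd$.

Let $f_t$ be the density of this conditional law at time $t_0+t$, and take
$\Phi(x)=x\log x$. By Jensen's inequality and Theorem~\ref{compare},
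$$
\frac{d}{dt}H_\pi(f_t)=-\sum_v\pi\big((f_t-\pi_{\{v\}}f_t)\log f_t\big)
\le-D_\pi(f_t)\le-\frac{H_\pi(f_t)}{A^*(J)} .
$$
By Pinsker's inequality the total variation distance from $\pi$ is at most
$\big(6nd\,e^{-t/A^*(J)}\big)^{1/2}$. This is at most $1/8$ when
$t=A^*(J)\log(1+384nd)$. Adding the probability $1/8$ of the excluded update
times completes the proof.
\end{proof}

Suppose that every edge has strength at most $\beta$. On a graph of maximum
degree $\Delta$ with $\theta=\tanh\beta<1/(\Delta-1)$, Fisher's self-avoiding
walk bound \cite{Fi} gives $\chi\le(1+\theta)/(1-(\Delta-1)\theta)$. On subgraphs
of a cubic lattice, $\chi$ is bounded whenever $\beta$ is below the critical
point of the Ising model on that lattice \cite{ABF}. In both cases \emph{every}
such system mixes in time $O(\log n)$, with a constant that does not depend on
the spin sets or the weights. The class of systems includes the ferromagnet
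itself, so neither threshold can be raised. At the threshold
$\theta=1/(\Delta-1)$, with $\Delta\ge3$, Pei \cite{Pei} shows that
$\chi\le17\sqrt n$ and that the middle term of \eqref{chi} is
$O(n^{\Delta/(\Delta-2)})$. All these systems then still mix in polynomial time.

\medskip

The case $n=2$ of Theorem~\ref{compare} is closely related to the bound of
Birkhoff and Hopf \cite{Bi,Hopf} on the contraction of a positive kernel in terms
of its cross-ratios. Newman \cite{Ne} compared Ising spin glasses with
ferromagnets through the random-cluster representation, to prove uniqueness of
the Gibbs state. Field-uniform functional inequalities for the ferromagnet in
terms of its susceptibility are due to Bauerschmidt and Dagallier \cite{BD} and
to Chen and Eldan \cite{CE}. For recent work on multi-spin systems by other
methods, see \cite{M1,M2}. Unlike a mixing criterion, Theorem~\ref{compare} makes
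no high-temperature assumption.

The idea of decomposing a measure while keeping one integral fixed is the
localization method of Lov\'asz and Simonovits \cite{LS}. We use it in the
extreme-point form of Fradelizi and Gu\'edon \cite{FG}. Eldan, Koehler and
Zeitouni \cite{EKZ} brought it to Ising models, using random fields orthogonal to
the test function to reduce the interaction to rank one. Our fields are
orthogonal to the test function as well. We use them first to reduce each spin
set to two points, and then to \emph{raise} every coupling to its largest allowed
value.

\section{Proof of the comparison theorem (Theorem~\ref{compare})}\label{sec:proof}

Fix $J$, the spin sets $S_v$, and a function $f$ on $\Omega$. Let $\K$ be the set
of distributions on $\Omega$ that come from systems of strength at most $J$. The
support of each $\mu\in\K$ is a product $\prod_vS'_v$, where
$S'_v=\{s:\psi_v(s)>0\}$. To show that a measure lies in $\K$, it suffices to
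check \eqref{strength} on the sets $S'_v$. Indeed, the interactions can be
extended to the remaining spins by composing with retractions $S_v\to S'_v$, and
this creates no new cross-ratios.

Call a distribution $\nu$ on $\Omega$ a {\bf needle} if there are a set
$U\subseteq V$, a field $g\in\R^U$, and distinct spins $s_v^+,s_v^-\in S_v$ for
$v\in U$, with the following property. Under $\nu$ the spins outside $U$ are
deterministic, and $\sigma_v=s_v^{x_v}$ for $v\in U$, where $x$ has law
$\mu^U_{J,g}$. Thus a needle is a relabeled ferromagnet whose couplings on $U$
are exactly $J$. We allow $U$ to be empty.

\begin{lemma}\label{concave}
If $f$ takes values in $I$, then $\mu\mapsto D_\mu(f)$ is continuous and concave
on the set of all probability measures on $\Omega$.
\end{lemma}

\begin{proof}
The term $\mu(\Phi(f))$ is linear in $\mu$. For a configuration $\xi$ outside a
block $B$, let $b_\xi$ be the $\mu$-probability of agreeing with $\xi$, and let
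$a_\xi$ be the integral of $f$ over that event. Both are linear in $\mu$, and
$$
\mu\big(\Phi(\mu_Bf)\big)=\sum_\xi b_\xi\,\Phi(a_\xi/b_\xi),
$$
where terms with $b_\xi=0$ are zero. The function $(a,b)\mapsto b\,\Phi(a/b)$ is
convex on the cone $\{b\ge0,\ b\min f\le a\le b\max f\}$, since $\Phi$ is convex.
It is continuous there, including at the origin, since $\Phi$ is continuous and
bounded on $[\min f,\max f]$.
\end{proof}

\begin{lemma}\label{needle}
If $C^*(J)<\infty$ and $f$ takes values in $I$, then every needle $\nu$ satisfies
$H_\nu(f)\le C^*(J)\,D_\nu(f)$.
\end{lemma}

\begin{proof}
Define $\iota:\{\pm1\}^V\to\Omega$ by letting $\iota(x)_v=s_v^{x_v}$ for
$v\in U$, and letting $\iota(x)_v$ be the deterministic spin of $\nu$ for
$v\notin U$. Let $\tilde\nu$ be $\mu^U_{J,g}$ with all spins outside $U$ set to
$+1$. Then $\iota$ acts site by site, maps the support of $\tilde\nu$ bijectively
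onto that of $\nu$, and carries $\tilde\nu$ to $\nu$. Hence
$H_\nu(f)=H_{\tilde\nu}(f\circ\iota)$ and $D_\nu(f)=D_{\tilde\nu}(f\circ\iota)$.

Put $h_u=g_u-\sum_{v\notin U}J_{uv}$ for $u\in U$, and $h_v=R$ for $v\notin U$.
Then $\mu_{J,h}\to\tilde\nu$ as $R\to\infty$. The desired inequality holds for
$f\circ\iota$ under each $\mu_{J,h}$, by the definition of $C^*(J)$. It passes to
the limit by Lemma~\ref{concave}.
\end{proof}

\begin{lemma}\label{compact}
The set $\K$ is compact.
\end{lemma}

\begin{proof}
By the normalization \eqref{normal}, each member of $\K$ can be represented with
probability vectors $\psi_v$ and with interactions that take values in
$[e^{-4J_{uv}},e^{4J_{uv}}]$ and satisfy \eqref{strength}. These parameters range
over a compact set. The normalizing constant $Z$ is bounded away from zero on
that set, so the distribution depends continuously on the parameters.
\end{proof}

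For $m\in\R$, let $\K_m=\{\mu\in\K:\mu(f)=m\}$. The next lemma is the heart of
the proof.

\begin{lemma}\label{split}
If $\mu\in\K_m$ is not a needle, then $\mu$ is the average of two distinct
members of $\K_m$.
\end{lemma}

\begin{proof}
We will find a function $\varphi$, not identically zero on the support
$\prod_vS'_v$ of $\mu$, such that
\begin{equation}\label{orth}
\mu(\varphi)=0,\qquad\mu(\varphi f)=0,
\end{equation}
and such that both measures $(1\pm\ep\varphi)\mu$ lie in $\K$ for small $\ep>0$.
By \eqref{orth} they then lie in $\K_m$. They are distinct, and their average is
$\mu$.

If $\varphi$ depends only on $\sigma_v$, then multiplying by $1\pm\ep\varphi$
changes only the weight $\psi_v$, so any nonzero solution of \eqref{orth} will
do. There is such a solution whenever $|S'_v|\ge3$, because \eqref{orth} imposes
just two linear conditions. We may therefore assume that $|S'_v|\le2$ for all
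$v$. Let $U=\{v:|S'_v|=2\}$.

For $v\in U$, label the two spins $s_v^+$ and $s_v^-$, and define
$x_v\in\{\pm1\}$ by $\sigma_v=s_v^{x_v}$. Put $c_v=\Cov_\mu(f,x_v)$. If $c_v=0$,
then $\varphi=x_v-\mu(x_v)$ solves \eqref{orth} and we are done. Otherwise,
exchanging the two labels if necessary, we may assume that
$$
c_v>0\qquad\hbox{for all }v\in U .
$$

Every positive function on $\{\pm1\}^2$ has the form $\exp(Kxy+ax+by+c)$, and
$e^{4K}$ is its cross-ratio. An interaction with a site outside $U$ depends on at
most one of the variables $x_v$. Hence the law of $x$ under $\mu$ is an Ising
measure on $U$, with some finite field and with couplings $K_{uv}$ satisfying
$|K_{uv}|\le J_{uv}$. Since $\mu$ is not a needle, there is a pair in $U$ with
$$
-J_{uv}\le K_{uv}<J_{uv}.
$$
For this pair take
$$
\varphi=c_v\big(x_u-\mu(x_u)\big)-c_u\big(x_v-\mu(x_v)\big).
$$
This function is not identically zero, it has mean zero, and
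$\mu(\varphi f)=c_vc_u-c_uc_v=0$.

It remains to see what the factor $G=1+t\varphi$, with $t=\pm\ep$, does to the
coupling between $u$ and $v$. As a function of $(x_u,x_v)$ it has the form
$a+bx_u+b'x_v$, with $b=tc_v$ and $b'=-tc_u$. Therefore
$$
G(+,+)\,G(-,-)-G(+,-)\,G(-,+)=(b-b')^2-(b+b')^2=4\ep^2c_uc_v>0 .
$$
So for \emph{both} signs of $t$, multiplying $\Psi_{uv}$ by $G$ increases
$K_{uv}$, by an amount that tends to zero with $\ep$. The other interactions are
unchanged. For small $\ep$ the new coupling lies in $(K_{uv},J_{uv}]$, and both
measures $(1\pm\ep\varphi)\mu$ belong to $\K$.
\end{proof}

\begin{theorem}\label{mixture}
Let $\pi$ have strength at most $J$, and let $f$ be any real function on
$\Omega$. Then $\pi$ is a finite convex combination $\sum_kp_k\nu_k$ of needles,
each of which satisfies $\nu_k(f)=\pi(f)$.
\end{theorem}

\begin{proof}
Let $m=\pi(f)$. By Lemma~\ref{compact}, $\K_m$ is a compact subset of the
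finite-dimensional space $\R^\Omega$. Its convex hull is then compact, and the
extreme points of the hull belong to $\K_m$. By Minkowski's theorem, every point
of the hull is a finite convex combination of extreme points. By
Lemma~\ref{split}, every extreme point is a needle.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{compare}]
We may assume that $C^*(J)<\infty$. Given $f:\Omega\to I$, decompose $\pi$ as in
Theorem~\ref{mixture}. All the needles give $f$ the same mean, so
$H_\pi(f)=\sum_kp_kH_{\nu_k}(f)$. Lemma~\ref{needle} and then Lemma~\ref{concave}
give
$$
H_\pi(f)\le C^*(J)\sum_kp_kD_{\nu_k}(f)\le C^*(J)\,D_\pi(f). \eqno\qedhere
$$
\end{proof}

The argument treats one function at a time, and $f\circ\iota$ depends on no more
sites than $f$ does. So Theorem~\ref{compare} remains true if, on both sides, we
consider only functions of the spins in a fixed set $W\subseteq V$. Taking $f$ to
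be an indicator compares conductances as well. For every event, some needle gives
that event the same probability as $\pi$ does and has no larger stationary flow
across its boundary.

The finiteness of the spin sets is not essential.

\begin{prop}\label{general}
Let the $S_v$ be measurable spaces, the $\psi_v$ probability measures on them,
and the $\log\Psi_{uv}$ bounded measurable functions for which \eqref{strength}
holds. If $C^*(J)<\infty$, then $H_\pi(f)\le C^*(J)D_\pi(f)$ for every bounded
measurable $f$ with values in $I$.
\end{prop}

\begin{proof}
Draw $N$ independent samples from each $\psi_v$. Let $\pi^N$ be the finite system
whose spins at $v$ are the $N$ sample indices, with uniform weights and with the
interactions evaluated at the sample points. It has strength at most $J$, so the
inequality holds for $\pi^N$.

Let $F$ be a bounded measurable function of the spins in a set $B$. Its average
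over the $N^{|B|}$ tuples of sample points has mean
$\int F\,\prod_{v\in B}d\psi_v$. It has variance at most $|B|\,\|F\|_\infty^2/N$,
since two tuples that differ in every coordinate are independent.

Apply this to $w=\prod\Psi_{uv}$ and to $wf$, with the spins outside $B$ frozen
at sample points. Those points are independent of the samples in $B$, and $w$ is
bounded away from $0$ and $\infty$. Hence the average of $|\pi^N_Bf-\pi_Bf|$ over
all tuples of sample points tends to zero in probability. Since $\Phi$ is
uniformly continuous on bounded subsets of $I$, another application of the
variance bound shows that $H_{\pi^N}(f)\to H_\pi(f)$ and
$D_{\pi^N}(f)\to D_\pi(f)$ in probability.
\end{proof}

The proof of Theorem~\ref{mixing} uses only bounded densities, so it too applies
in this setting. In particular it covers $O(N)$ models with couplings of either
sign and arbitrary fields.

\section{Comparison with zero-field dynamics}

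Theorem~\ref{compare} involves the worst external field. For the relaxation time,
the field can be traded for a change of temperature. The device is the classical
one of duplicate variables, as in Lebowitz \cite{Le}. For the model on a subset
$U$, the block $B$ is understood to mean $B\cap U$.

\begin{theorem}\label{double}
For any block rates, every system of strength at most $J$ satisfies
$$
T(\pi)\le\max_{U\subseteq V}T\big(\mu^U_{2J,0}\big).
$$
\end{theorem}

\begin{proof}
Call the right side $T_0$, and assume that it is finite. By
Theorem~\ref{compare} we may take $\pi=\mu_{J,h}$. Let $x$ and $y$ be independent
samples from $\pi$, and let $U=\{v:x_v\ne y_v\}$. Let ${\mathcal F}$ be the
$\sigma$-field generated by $U$ and the common spins outside $U$.

Given ${\mathcal F}$, the pair $(x,y)$ is determined by $x_U$, since $y_U=-x_U$.
In the product weight $\pi(x)\pi(y)$, the fields on $U$ cancel, and so do the
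interactions between $U$ and its complement. The interactions within $U$ are
doubled. Thus $x_U$ has conditional law $\mu^U_{2J,0}$.

Given a function $f$, put $F=f(x)-f(y)$. Reversing $x_U$ exchanges $x$ and $y$,
so $\E[F\mid{\mathcal F}]=0$. The Poincar\'e inequality for $\mu^U_{2J,0}$ gives
$$
2\Var_\pi(f)=\E\Var(F\mid{\mathcal F})
\le T_0\sum_B\alpha_B\,\E\Var\big(F\mid{\mathcal F},\,x_{U\setminus B}\big).
$$
The conditioning in the $B$th term determines both $x$ and $y$ outside $B$.
Conditioning on less can only increase an expected conditional variance, so that
term is at most
$$
\E\Var\big(F\mid x_{V\setminus B},\,y_{V\setminus B}\big)
=2\,\pi\big((f-\pi_Bf)^2\big).
$$
The equality holds because $x$ and $y$ remain independent under this
conditioning. Summing over $B$, we get $\Var_\pi(f)\le T_0\,D_\pi(f)$.
\end{proof}

\subsection{Fields can slow a path}\label{sec:path}

One might hope that Theorem~\ref{double} holds with $J$ in place of $2J$, or even
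that $T^*(J)=T(\mu_{J,0})$. The static analogue of the latter is true, by the
inequality of Ding, Song and Sun, and together with Corollary~\ref{monotone} it
would prove Peres's conjecture. Both hopes fail.

\begin{theorem}\label{path}
Consider single-site dynamics on the path with vertices $1,\dots,n$, where
$n\ge3$.
\begin{enumerate}
\item If every edge has coupling $\beta\ge0$, there is a field for which the
relaxation time is at least $e^{4\beta(1-1/n)}/(2n)$.
\item If every edge has coupling $\kappa\ge0$ and the field is zero, the
relaxation time on every induced subgraph is at most $ne^{2\kappa}+n^2$.
\end{enumerate}
Consequently, for no $c<2$ does Theorem~\ref{double} hold with $cJ$ in place of
$2J$, even up to a factor depending on the graph.
\end{theorem}

\begin{proof}
For the first part, let $h_v=2\beta/n$ for $1<v<n$, and let
$h_1=h_n=2\beta/n-\beta$. Identify a configuration with its set $P$ of plus
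sites, and let $k(P)$ be the number of maximal intervals in $P$. The number of
edges leaving $P$, plus $|P\cap\{1,n\}|$, equals $2k(P)$. Therefore
$$
\frac{\pi(P)}{\pi(\emptyset)}=\exp\Big(-4\beta\Big(k(P)-\frac{|P|}n\Big)\Big).
$$
In particular $\pi(V)=\pi(\emptyset)$, so $\pi(\emptyset)\le1/2$. The indicator
of the configuration $\emptyset$ thus has variance at least $\pi(\emptyset)/2$.
Its Dirichlet form is at most
$\sum_v\pi(\{v\})=n\,\pi(\emptyset)\,e^{-4\beta(1-1/n)}$. The ratio gives the
lower bound.

For the second part, an induced subgraph is a disjoint union of paths, and its
relaxation time is the largest of theirs. A single vertex has relaxation time
$1$, so consider a path with $\ell$ vertices, $2\le\ell\le n$. Start from all
pluses. The vector $m(t)$ of expected spins satisfies $m'=Lm$, where
$$
(Lm)_i=-m_i+\tanh(2\kappa)\,\frac{m_{i-1}+m_{i+1}}2\quad(1<i<\ell),
\qquad (Lm)_1=-m_1+\tanh(\kappa)\,m_2,
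$$
and the other endpoint is symmetric.

Put $\omega_i=ne^{2\kappa}+i(\ell+1-i)$. At an interior vertex, the average of
$\omega_{i-1}$ and $\omega_{i+1}$ is $\omega_i-1$, so $(L\omega)_i\le-1$. At an
endpoint, using $1-\tanh\kappa\ge e^{-2\kappa}$,
$$
(L\omega)_1=(\omega_2-\omega_1)-(1-\tanh\kappa)\,\omega_2\le(\ell-2)-n\le-1 .
$$
Hence $L\omega\le-\omega/M$ with $M=ne^{2\kappa}+n^2\ge\max_i\omega_i$. Since $L$
has nonnegative off-diagonal entries and $m(0)\le\omega$, it follows that
$m(t)\le e^{-t/M}\omega$. Under the monotone coupling, the chains started from
all pluses and all minuses differ at time $t$ with probability at most
$\sum_im_i(t)$. So the distance to stationarity from any starting state decays at
exponential rate at least $1/M$, and the relaxation time is at most $M$.

Finally, given $c<2$, choose $n$ with $4(1-1/n)>2c$. Take $\kappa=c\beta$ and let
$\beta\to\infty$.
\end{proof}

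For $c=1$ we can take $n=3$. Thus the supremum over fields in
Theorem~\ref{compare} cannot be dropped. Corollary~\ref{monotone} gives
$T(\mu_{J,0})\le T(\mu_{J',0})$ for all $J\le J'$ whenever zero is the worst field
for $J'$. Whether this inequality holds for all $J'$, as Peres conjectured,
remains open.

\end{document}
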